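\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\Proof}{\medskip\noindent{\it Proof --- \ }}
\newcommand{\fin}{\hfill\rule{2mm}{2mm}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wd}{\mathbb{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\op}[1]{\mathsf{#1}}
\newcommand{\rv}[1]{\overleftarrow{#1}}
\newcommand{\ba}{\bs{\alpha}}
\newcommand{\bb}{\bs{\beta}}
\newcommand{\bg}{\bs{\gamma}}
\newcommand{\bsg}{\bs{\sigma}}
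\newcommand{\bt}{\bs{\tau}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bh}{\hat{\mf{b}}}
\newcommand{\ms}{\mathsf{m}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}
{\LARGE\bf On the convergence of multipoint functions and the Wightman axioms in the Sinh-Gordon 1+1 dimensional quantum field theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}
\centerline{\bf Abstract}
\medskip

We prove the conjecture of Kozlowski and Simon that the bootstrap series for the $k$-point functions of the Sinh-Gordon model converges at totally space-like separations, and show that it converges in the whole forward tube as well. For the exponential fields and their descendants we establish polynomial energy bounds. We deduce, at every coupling and without any convergence assumption, that these fields satisfy the Wightman axioms, are asymptotically complete and reproduce the Sinh-Gordon $S$-matrix.

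\tableofcontents

\section{Introduction}

In the bootstrap approach, an integrable quantum field theory in 1+1 dimensions is specified by its scattering matrix. Its fields are then recovered by solving functional equations for their matrix elements, the form factors \cite{KW,Sm}. The Sinh-Gordon model, whose $S$-matrix goes back to \cite{VG}, is the standard testing ground for this method, and its form factors are known explicitly \cite{FMS,Lu,BrL,BK,FL}. The outcome, however, is only a family of quadratic forms $\op{O}(x)$ on a Fock space. To obtain a quantum field theory one must show that the smeared forms can be multiplied, so that
\begin{equation}\label{intro}
\big(\Omega,\op{O}_1[g_1]\cdots\op{O}_k[g_k]\Omega\big)\;=\;\sum_{\bs r\in\mathbb N^{k-1}}\big(\Omega,\op{O}_1[g_1]\op{P}_{r_1}\op{O}_2[g_2]\cdots\op{P}_{r_{k-1}}\op{O}_k[g_k]\Omega\big)
\end{equation}
makes sense, and that the Wightman axioms \cite{SW} hold. Here $\op P_r$ projects on the $r$-particle states.

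Kozlowski \cite{Koz} proved convergence for space-like two-point functions. Kozlowski and Simon \cite{KS1} constructed each term of \eqref{intro} as a tempered distribution, computed it in closed form at totally space-like separations, and conjectured that the sum converges there. In \cite{KS2} they derived the Wightman axioms under the assumption that the series converge. A different route starts from wedge-local fields \cite{Le03,BL}. It gives local observables abstractly, in sufficiently large double cones \cite{Le08,AL}. Bostelmann and Cadamuro \cite{BC1,BC2} related it to form factors and obtained closed local operators in the Ising model, without controlling their products. The Euclidean Sinh-Gordon measure has also been studied by probabilistic methods, see \cite{ABBD}.

The present work settles the convergence problem. Theorem \ref{thmconv} proves the conjecture of \cite{KS1} for all $k$ and all operators considered there, and extends the convergence to the forward tube. For such general operators one cannot have convergence on Schwartz functions: we exhibit a solution of the bootstrap axioms whose two-point function is not tempered. For the exponential fields $\op V_\nu$, the Sinh-Gordon field and their descendants, much more is true. They obey polynomial energy bounds, for instance
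\begin{equation}\label{introbound}
\big\|\bs 1_{\op H\le E}\,\op V_\nu(0)\,\bs 1_{\op H\le E}\big\|\;\le\; C_\nu\,(E/\ms)^{\Re[\nu(1-\nu)]/(2\mf b\bh)}\,,\qquad 0\le\Re\nu\le1,\quad E\ge\ms .
\end{equation}
For real $\nu$, the exponent is the scaling dimension of the corresponding Liouville exponential. From these bounds we obtain our main result, Theorem \ref{thmmain}. These fields are tempered Wightman fields with the prescribed scattering, and \eqref{intro} converges for all Schwartz test functions. As a by-product, the vacuum is cyclic for the algebras of \cite{BL,Le08} in arbitrarily small double cones.

Both parts rely on the Gaussian structure of the form factors discovered by Lukyanov \cite{Lu,BrL}. In the first part we read it as a Coulomb gas on a cylinder and smear the charges in the manner of Onsager \cite{On}. Positivity of the pair potential and the rate $N^2/\ln^3N$ already appear in \cite{Koz}. The second part rests on an observation that we have not found in the literature. The full matrix element, Dirac masses included, is a scalar product of coherent vectors, and for the identity operator this yields an isometric embedding of the Hilbert space into a bosonic Fock space. Imaginary exponentials thereby become multiples of compressed Weyl operators, and the three-lines theorem gives the other exponentials. The passage from energy bounds to local fields adapts arguments of \cite{FH,BC1,BC2}.

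The paper is organised as follows. Section \ref{sec2} recalls the operators of the model and the results that we use. Section \ref{sec3} sums the truncated correlation functions: Subsection \ref{sec31} bounds the form factors, Subsection \ref{sec32} proves convergence and Subsection \ref{sec33} gives the non-tempered example. Section \ref{sec4} establishes the Gram representation in Subsection \ref{sec41} and the energy bounds in Subsection \ref{sec42}. Section \ref{sec5} constructs the fields and ends with the main theorem. Auxiliary facts are collected in the Appendix.

\section{The operator content of the Sinh-Gordon model}\label{sec2}

We fix the mass $\ms>0$ and the coupling $0<\mf b<1/2$, and put $\bh=\frac12-\mf b$, $\mf s=\sin2\pi\mf b$. The scattering function
\begin{equation}
S(\beta)=\frac{\sinh\beta-\ii\mf s}{\sinh\beta+\ii\mf s}
\end{equation}
satisfies $S(-\beta)=S(\beta+\ii\pi)=1/S(\beta)$, and $|S|\le1$ for $0\le\Im\beta\le\pi$. We write $\beta_{ab}=\beta_a-\beta_b$, and $\rv\bb$ for the vector $\bb$ read backwards. A scalar added to a vector is added to each entry. Scalar products are antilinear on the left. Positive constants $c,C$ may depend on $\ms$, $\mf b$, $k$ and the operators involved.

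\subsection{The basic operators}

The Hilbert space is $\mf h=\bigoplus_{n\ge0}L^2\big(\R^n_>,\dd^n\beta/(2\pi)^n\big)$, where $\R^n_>=\{\beta_1>\dots>\beta_n\}$, and $\Omega$ is the vacuum. Boosts shift all rapidities. The translation $\op U(x)$ multiplies by $\ee^{\ii\bar p(\bb)\cdot x}$, where $\bar p(\bb)=\sum_jp(\beta_j)$, $p(\beta)=\ms(\cosh\beta,\sinh\beta)$ and $x\cdot y=x_0y_0-x_1y_1$. The Hamiltonian $\op H$ multiplies by $\bar p_0$, and
\begin{equation}
\mc D=\bigcap_{l\ge0}\operatorname{Dom}\op H^l\,,\qquad\|\Psi\|_l=\|(1+\op H)^l\Psi\|\,.
\end{equation}
The vectors with finitely many components, all compactly supported, form a dense subspace $\mc D_0$ of $\mc D$. We denote by $\Pi_L$ the projection on the wave functions supported in $\max_j|\beta_j|\le L$.

The improper basis vectors $|\bb\rangle$ are extended to unordered rapidities by
\begin{equation}\label{exch}
|\dots,\beta_a,\beta_{a+1},\dots\rangle=S(\beta_a-\beta_{a+1})\,|\dots,\beta_{a+1},\beta_a,\dots\rangle\,.
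\end{equation}
Let $z^\dagger(\theta)|\bb\rangle=|\theta,\bb\rangle$, let $z(\theta)$ be its adjoint, and put $z^\#(u)=\int u(\theta)z^\#(\theta)\,\dd\theta/2\pi$. One has $\|z^\#(u)\op P_n\|\le\sqrt{n+1}\,\|u\|$. The wedge-local field of \cite{Le03} is
\begin{equation}
\op Z[g]=z^\dagger(g^+)+z(g^-)\,,\qquad g^\pm(\theta)=\tilde g(\pm p(\theta))\,,\qquad\tilde g(p)=\int g(x)\ee^{\ii p\cdot x}\dd^2x\,.
\end{equation}
It maps $\mc S(\R^{1,1})\times\mc D$ continuously to $\mc D$. For real $g$ it is essentially self-adjoint, and finite particle vectors are entire for it. Let $\Wd=\{y:y_1<-|y_0|\}$, and let $\mc R(x)$ be the von Neumann algebra generated by the $\ee^{\ii\op Z[g]}$ with $g$ real and supported in $\Wd+x$. Let $\op J$ be the antiunitary operator with $\op J|\bb\rangle=|\rv\bb\rangle$. Buchholz and Lechner \cite[Proposition 3.1]{BL} proved the duality
\begin{equation}\label{duality}
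\mc R(x)'=\op J\,\mc R(-x)\,\op J\,.
\end{equation}

\subsection{The form factors}

Let $F$ be the minimal form factor, recalled in Appendix \ref{appF}, and let $\kappa=(\mf sF(\ii\pi))^{-1/2}>0$. For signs $\sigma,\sigma'$ and $\bsg\in\{\pm1\}^n$ set
\begin{gather}
\Phi_{\sigma\sigma'}(\beta)=F(\beta)\Big\{1+\frac{\ii(\sigma-\sigma')\mf s}{2\sinh\beta}\Big\}=F\big(\beta+\tfrac{\ii\pi}2(\sigma-\sigma')\big)^{\sigma\sigma'},\label{Phi}\\
\psi_{\bsg}(\bb)=\prod_{j=1}^n(-\ii\kappa\sigma_j)\prod_{a<b}\Phi_{\sigma_a\sigma_b}(\beta_{ab})\,.
\end{gather}
The $\Phi_{\sigma\sigma'}$ are holomorphic near $0\le\Im\beta<\pi$. For real arguments,
\begin{equation}\label{sym}
\Phi_{\sigma\sigma'}(\beta)=S(\beta)\Phi_{\sigma'\sigma}(-\beta)\,,\qquad\overline{\psi_{\bsg}(\bb)}=\psi_{-\rv\bsg}(\rv\bb)\,.
\end{equation}
With $\sigma_j=(-1)^{\ell_j}$, and a factor $(-\ii\kappa)^n$ taken out of $p_n$, the $\mc K$-transform of \cite{BK} reads
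\begin{equation}\label{FF}
\mc F_n(\bb)=\sum_{\bsg\in\{\pm1\}^n}\psi_{\bsg}(\bb)\,p_n(\bb\,|\,\bsg)\,.
\end{equation}

\begin{defin}
An operator $\op O$ is \emph{admissible} if its form factors are given by \eqref{FF} and satisfy the bootstrap axioms I--IV of \cite{KS1}. Here the $p_n$ are required to be entire, $2\ii\pi$-periodic, symmetric in the pairs $(\beta_j,\sigma_j)$, and such that, for some $\mf w\ge0$,
\begin{equation}\label{growth}
|p_n(\bb\,|\,\bsg)|\le C^{n+1}\prod_j\ee^{\mf w|\Re\beta_j|}\,.
\end{equation}
\end{defin}

This covers conditions a)--d) of \cite[Proposition 2.1]{KS1}, with the constant in d) allowed to grow geometrically in $n$. The mutual locality index of such operators is trivial. Entire, periodic and symmetric $p_n$ solve the axioms, see Lemma \ref{lemA1}, as soon as they have a definite spin, obey \eqref{growth} and satisfy
\begin{equation}\label{rec}
p_{n+2}(\beta+\ii\pi,\beta,\bb\,|-\sigma,\sigma,\bsg)=p_n(\bb\,|\,\bsg)\,.
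\end{equation}
The basic solutions of \eqref{rec} are the power sums $q_l(\bb\,|\,\bsg)=\sum_j\sigma_j^{l+1}\ee^{l\beta_j}$, $l\in\Z$.

\begin{defin}
$\mf F$ is the linear span of the admissible operators with $p_n=\op p\big(q(\bb\,|\,\bsg)\big)$, where $\op p(q)=M(q)\,\ee^{\ii\pi\nu q_0}$, $\nu\in\mathbb C$, and $M$ is a monomial in the $q_l$.
\end{defin}

The choice $M=1$ gives the exponential field $\op V_\nu$, normalised to have vacuum expectation value one. The Sinh-Gordon field is proportional to $\partial_\nu\op V_\nu|_{\nu=0}$. The other monomials give the higher $\nu$-derivatives and the descendant operators of Feigin and Lashkevich \cite{FL}.

\subsection{The multi-particle kernels and the truncated correlation functions}

The kernel of $\op O=\op O(0)$ between $\langle\ba|$ and $|\bb\rangle$ is \cite[Lemma 2.4]{KS1}
\begin{equation}\label{kernel}
\mc M(\ba;\bb)=\sum\Delta(A_1|B_1)\,S\big(\rv A\,\big|\rv{A_2}\cup\rv{A_1}\big)\,S(B|B_1\cup B_2)\,\mc F\big(\rv{A_2}+\ii\pi-\ii0,B_2\big)\,.
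\end{equation}
One sums over all ways of pairing a subset $A_1$ of the entries of $A=\ba$ with a subset $B_1$ of the entries of $B=\bb$. The sets $A_2,B_2$ are the complements, and $\Delta$ is the product of $2\pi\delta(\alpha-\beta)$ over the pairs. The two $S$-factors are those produced by \eqref{exch} when the paired variables are brought to the front of the bra and of the ket. The formula is compatible with \eqref{exch}. For $\op O\in\mf F$ it defines a form on $\mc D_0$, by Lemma \ref{lemA2}. We put $\op O[g]=\int g(x)\op U(x)\op O\op U(x)^{-1}\dd^2x$.

Let $\mc W_{\bs r}$ be the term of index $\bs r$ in \eqref{intro}. It is defined in \cite{KS1} by replacing $\ii0$ with $\ii\eps$ in each kernel and removing the regulators. For $\bs n=(n_{ba})_{1\le a<b\le k}$ and small shifts $\eta^{(ba)}>0$, increasing with $(b,a)$ in the lexicographic order, set
\begin{multline}\label{wn}
w_{\bs n}(\bs z)=\frac1{\bs n!\,(2\pi)^{|\bs n|}}\prod_{b>a}\int_{(\R+\ii\eta^{(ba)})^{n_{ba}}}\!\!\dd\bg^{(ba)}\;\prod_{b>a}\ee^{\ii\bar p(\bg^{(ba)})\cdot z_{ba}}\prod_{v>p>u>s}\,\prod_{j,l}S\big(\gamma^{(vu)}_j-\gamma^{(ps)}_l\big)\\
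\times\prod_{p=1}^k\mc F^{(\op O_p)}\Big(\rv{\bg^{(p\,p-1)}}+\ii\pi,\dots,\rv{\bg^{(p1)}}+\ii\pi,\bg^{(kp)},\dots,\bg^{(p+1\,p)}\Big)\,.
\end{multline}
Let $\mc N_{\bs r}$ be the set of $\bs n$ with $\sum_{a\le q<b}n_{ba}=r_q$ for all $q$. Let
\begin{equation}
\mc X_+=\{\bs x\in(\R^{1,1})^k:\ x_{ba}\in\Wd\ \text{ for all } b>a\}\,.
\end{equation}
We use the following results \cite[Propositions 3.2 and 4.7, Theorem 4.9]{KS1}. The $\mc W_{\bs r}$ are tempered distributions in the differences $x_{a+1\,a}$, with spectrum in the product of forward cones, and
\begin{equation}\label{KS}
\mc W_{\bs r}=\sum_{\bs n\in\mc N_{\bs r}}w_{\bs n}\qquad\text{on }\mc X_+\,.
\end{equation}
Conjecture 4.10 of \cite{KS1} asserts that on $\mc X_+$ the full $k$-point function $\sum_{\bs r}\mc W_{\bs r}$ is a smooth function, equal to $\sum_{\bs n}w_{\bs n}$.

\section{Summation of the truncated correlation functions}\label{sec3}

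\subsection{An auxiliary bound}\label{sec31}

\begin{prop}\label{propOns}
Let $\op O$ be admissible, $n\ge1$ and $0<\delta\le1$. Suppose that
\[
\Im\beta_1\ge\dots\ge\Im\beta_n\ge\Im\beta_1-\pi+\delta\qquad\text{and}\qquad L\ge1+\max_j|\Re\beta_j|\,.
\]
Then, with constants independent of $n$, $\delta$ and $L$,
\begin{equation}\label{Ons}
|\mc F_n(\bb)|\le C^{n+1}\Big(\frac n\delta\Big)^{n/2}\exp\Big\{\mf wnL-\frac c{L^3}\Big|\sum_j\ee^{\ii\Im\beta_j}\Big|^2\Big\}\,.
\end{equation}
\end{prop}

\Proof
By \eqref{growth} it suffices to bound each of the $2^n$ functions $\psi_{\bsg}$. Set $G(z)=-\ln|F(z)|$ for $0\le\Im z\le2\pi$. This is a function on the cylinder $\mathbb C/2\ii\pi\Z$. For $0\le y\le2\pi$ one has
\[
\cosh\big(\xi(\pi-y)\big)=\frac{\xi\sinh\pi\xi}\pi\sum_{l\in\Z}\frac{\ee^{\ii ly}}{\xi^2+l^2}\,.
\]
Hence \eqref{Fint} gives, in the sense of distributions,
\begin{equation}\label{GF}
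G(x+\ii y)=\frac1{2\pi}\sum_{l\in\Z}\int_\R\frac{\mu(\xi)}{\xi^2+l^2}\,\ee^{\ii\xi x+\ii ly}\,\dd\xi\,,\qquad\mu\ge0\,.
\end{equation}
In particular $G$ is even. Place a charge $\sigma_j$ at $z_j=\beta_j+\ii\pi\sigma_j/2$. For $a<b$ we claim that
\[
|\Phi_{\sigma_a\sigma_b}(\beta_{ab})|\le\exp\{-\sigma_a\sigma_bG(z_a-z_b)\}\,.
\]
By \eqref{Phi} this is an equality, except when $(\sigma_a,\sigma_b)=(-,+)$. In that case it follows from $\Phi_{-+}(\beta)=S(\beta)/F(\ii\pi-\beta)$ and $|S(\beta_{ab})|\le1$.

Let $\upsilon_j$ be the uniform probability measure on the circle of radius $r=\delta/(3n)$ about $z_j$. Put $\upsilon=\sum_j\sigma_j\upsilon_j$ and $\mc I=\iint G(z-z')\,\dd\upsilon(z)\dd\upsilon(z')$. The function $F(z)/\sinh(z/2)$ has no zero in $0\le\Im z\le2\pi$, and its logarithmic derivative is bounded there. So $G$ is the sum of a Lipschitz function on the cylinder and of $-\ln|\sinh(z/2)|$, which is superharmonic and is harmonic away from the origin. Therefore
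\[
\iint G\,\dd\upsilon_a\dd\upsilon_b\le G(z_a-z_b)+Cr\,,\qquad\iint G\,\dd\upsilon_a\dd\upsilon_a\le\ln(1/r)+C\,.
\]
Moreover $\iint G\,\dd\upsilon_a\dd\upsilon_b\ge G(z_a-z_b)-Cr$ when the two points are more than $2r$ apart. This applies to opposite charges, which are at distance at least $\delta$. Since $rn^2\le n$, we get
\begin{equation}\label{smear}
\sum_{a<b}\sigma_a\sigma_bG(z_a-z_b)\ \ge\ \tfrac12\mc I-\tfrac n2\ln(n/\delta)-Cn\,.
\end{equation}

Let $\hat\upsilon(\xi)=\int\ee^{\ii\xi x+\ii y}\dd\upsilon$. Keeping only the mode $l=1$ in \eqref{GF} gives
\[
\mc I\ge\frac1{2\pi}\int\frac{\mu(\xi)}{1+\xi^2}\,|\hat\upsilon(\xi)|^2\,\dd\xi\,.
\]
Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[-1,1]$ and $\int\chi=0$, and write $\chi(x)=\int\hat\chi(\xi)\ee^{\ii\xi x}\dd\xi$. As $\sigma_j\ee^{\ii\Im z_j}=\ii\ee^{\ii\Im\beta_j}$, we have
\[
\ii J_0(r)\sum_j\ee^{\ii\Im\beta_j}=\int\chi(x/L)\,\ee^{\ii y}\,\dd\upsilon=\int L\hat\chi(L\xi)\,\hat\upsilon(\xi)\,\dd\xi\,,
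\]
where the Bessel function satisfies $J_0(r)\ge1/2$. Now $(1+\xi^2)/\mu(\xi)\le C(\xi^{-2}+\xi^2)$ and $\hat\chi(0)=0$. The Cauchy--Schwarz inequality thus yields
\[
\Big|\sum_j\ee^{\ii\Im\beta_j}\Big|^2\le C\,\mc I\int(\xi^{-2}+\xi^2)\,L^2|\hat\chi(L\xi)|^2\,\dd\xi\le CL^3\,\mc I\,.
\]
Together with \eqref{smear}, this proves \eqref{Ons}. \fin

\subsection{Convergence of the series}\label{sec32}

The forward tube is $\mc T=\{\bs z:d(\bs z)>0\}$, where $d(\bs z)=\min_a\big(\Im(z_{a+1\,a})_0-|\Im(z_{a+1\,a})_1|\big)$.

\begin{theorem}\label{thmconv}
Let $k\ge2$ and let $\op O_1,\dots,\op O_k$ be admissible.
\begin{itemize}
\item[i)] Every point of $\mc X_+$ has a complex neighbourhood on which
\[
|w_{\bs n}|\le C\exp\big\{-c|\bs n|^2/\ln^3(2+|\bs n|)\big\}\,.
\]
Hence $\mc W=\sum_{\bs n}w_{\bs n}$ is real-analytic on $\mc X_+$. For each $g\in C_c^\infty(\mc X_+)$ the series $\sum_{\bs r}\mc W_{\bs r}[g]$ converges absolutely to $\int\mc Wg$. Thus Conjecture 4.10 of \cite{KS1} holds.
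\item[ii)] For small enough shifts, \eqref{wn} defines holomorphic functions on $\mc T$, and $\sum_{\bs n\in\mc N_{\bs r}}w_{\bs n}$ has boundary value $\mc W_{\bs r}$. The series $\sum_{\bs n}w_{\bs n}$ converges locally uniformly on $\mc T$, and
\[
\sum_{\bs n}|w_{\bs n}(\bs z)|\le\exp\big\{C\ln^5\big(2+|\bs z|+1/d(\bs z)\big)\big\}\,.
\]
\end{itemize}
\end{theorem}

\Proof
For ordered shifts in $(0,1]$ the integrand of \eqref{wn} has no poles. By Cauchy's theorem, the shifts can be moved as long as they stay ordered and the exponentials keep decaying. We take $\eta^{(ba)}=(kb+a)\delta$ with $0<\delta\le1/(2k^2)$. For $z=x+\ii y$ and real $\theta$,
\[
\Im\big[p(\theta+\ii\eta)\cdot z\big]=\cos\eta\;p(\theta)\cdot y+\ms\sin\eta\,(x_0\sinh\theta-x_1\cosh\theta)\,.
\]
Consequently the inequality
\begin{equation}\label{decay}
\Im\big[p(\theta+\ii\eta^{(ba)})\cdot z_{ba}\big]\ge\varkappa\cosh\theta\qquad(\theta\in\R,\ b>a)
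\end{equation}
holds, with fixed $\delta$ and $\varkappa>0$, in a complex neighbourhood of any point of $\mc X_+$. On $\mc T$ it holds with $\delta=c\min\{1,d(\bs z)/(1+|\bs z|)\}$ and $\varkappa=c\min\{1,d(\bs z)\}$.

Assume \eqref{decay} and let $\lambda\ge2$ be such that $\delta,\varkappa\ge\ee^{-\lambda}$. Put $N=|\bs n|\ge1$ and $\ell=\lambda+\ln N$. We shall prove that
\begin{equation}\label{master}
|w_{\bs n}|\le\exp\{C\lambda^5-cN^2/\ell^3\}\,.
\end{equation}
The arguments of the $S$-factors in \eqref{wn} lie in $0\le\Im\beta\le\pi$, so these factors are bounded by one. The arguments of each form factor satisfy the hypotheses of Proposition \ref{propOns}, because $\eta^{(p+1\,p)}-\eta^{(p\,p-1)}\ge\delta$. For the $p$-th form factor, the sum in \eqref{Ons} is
\[
D_p=\sum_{b>p}n_{bp}\,\ee^{\ii\eta^{(bp)}}-\sum_{a<p}n_{pa}\,\ee^{\ii\eta^{(pa)}}\,.
\]
These sums telescope:
\[
\Re(D_1+\dots+D_q)=\sum_{a\le q<b}n_{ba}\cos\eta^{(ba)}\ge r_q/2\,.
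\]
Since $\sum_qr_q\ge N$, it follows that $\sum_p|D_p|^2\ge cN^2$.

Let $\theta_1,\dots,\theta_N$ be the real parts of the integration variables and $L=1+\max_j|\theta_j|$. The integrand is bounded by
\[
\ee^{CN\ell}\,\exp\Big\{CNL-\frac{cN^2}{L^3}-\frac\varkappa2\cosh(L-1)\Big\}\prod_{j=1}^N\ee^{-\frac\varkappa2\cosh\theta_j}\,.
\]
The last product has integral at most $\ee^{CN\ell}$. For a large enough constant $A$ and $L\ge A\ell$, one has $\frac\varkappa2\cosh(L-1)\ge CNL+N^2$. For $L\le A\ell$, the braces are at most $CAN\ell-cN^2/(A\ell)^3$. Hence $|w_{\bs n}|\le\exp\{CN\ell-cN^2/\ell^3\}$.

The quantity $CN\ell-\frac c2N^2/\ell^3$ is positive only if $N\le C'\ell^4$. This forces $\ell\le C''\lambda$, so the quantity is then $\mathrm O(\lambda^5)$. This proves \eqref{master}.

There are at most $(N+1)^{k^2}$ indices with $|\bs n|=N$. So \eqref{master} gives all the bounds and convergence statements, and \eqref{KS} completes i). Finally, $\sum_{\bs n\in\mc N_{\bs r}}w_{\bs n}$ and the Fourier--Laplace extension of $\mc W_{\bs r}$ are holomorphic on $\mc T$ and have the same boundary value on the open set $\mc X_+$. They therefore coincide \cite[Theorem 2-17]{SW}. \fin

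\subsection{An obstruction to temperedness}\label{sec33}

\begin{prop}\label{propcounter}
There are an admissible operator $\op O$ and a Schwartz function $g$ such that, for $k=2$ and $\op O_1=\op O_2=\op O$, one has $\sum_r\mc W_r[\bar g\otimes g]=+\infty$.
\end{prop}

\Proof
Take $p_n=\bs 1_{\{\sum\sigma_j=0\}}\cosh\big(2\sum_j\sigma_j\beta_j\big)$. It has spin zero and satisfies \eqref{growth} and \eqref{rec}. (Condition b) of \cite{KS1} is only met for $\ell_1\ne\ell_2$, but no other values enter the residue axiom.) By \eqref{sym}, $\mc F_n(\rv\bb)=\overline{\mc F_n(\bb)}$ for real $\bb$. Hence $\sum_r\mc W_r[\bar g\otimes g]=\int|\tilde g|^2\dd\varpi$, where $\varpi$ is the image under $\bar p$ of the positive measure $\bigoplus_n|\mc F_n|^2\dd^n\beta/(2\pi)^n$.

Let $n=2j$ and $\bb=(\bb'+t,\bb''-t)$, with $\bb',\bb''$ in a fixed compact box of $\R^j_>$. As $t\to+\infty$, the factors $\Phi$ linking the two groups tend to one. The two terms of \eqref{FF} in which $\bsg$ is constant on each group dominate, and are asymptotically equal. Thus $|\mc F_{2j}(\bb)|\ge c_j\ee^{4jt}$, while $\bar p_0(\bb)\le C_j\ee^t$. So $\varpi(\{p_0\le E\})\ge c_j'E^{8j}$ for every $j$ and all large $E$. It suffices to take $\tilde g(p)=\sum_jE_j^{-j}\chi(p/E_j)$, where $0\le\chi\in C_c^\infty(\R^2)$ equals one on $|p|\le2$ and $E_j$ increases fast enough. \fin

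\section{Towards the quantum fields: polynomial energy bounds}\label{sec4}

\subsection{A Gram representation for the kernels}\label{sec41}

Let $\mf k=L^2(\R,\varrho(\xi)\dd\xi)$, with the positive weight $\varrho$ of \eqref{Fint}. For small $\eps>0$ consider the vectors
\[
v^\eps_{\theta,\sigma}(\xi)=\sigma\exp\big\{\sigma(\tfrac\pi2-\eps)\xi-\ii\xi\theta\big\}\in\mf k\,,\qquad v^\eps_{\bb,\bsg}=\sum_jv^\eps_{\beta_j,\sigma_j}\,.
\]
By \eqref{Fint},
\begin{equation}\label{vv}
\exp\big(v^\eps_{\alpha,\tau},v^\eps_{\beta,\sigma}\big)=
\begin{cases}
1/F(\alpha-\beta+2\ii\eps)&\text{if }\tau=\sigma=+,\\
1/F(\beta-\alpha+2\ii\eps)&\text{if }\tau=\sigma=-,\\
F(\alpha-\beta+\ii\pi)&\text{if }\tau\ne\sigma.
\end{cases}
\end{equation}
For $\bt\in\{\pm1\}^n$ and $\bsg\in\{\pm1\}^m$ set
\begin{equation}\label{Keps}
K^\eps_{\bt\bsg}(\ba;\bb)=\overline{\psi_{\bt}(\ba)}\,\psi_{\bsg}(\bb)\,\exp\big(v^\eps_{\ba,\bt},v^\eps_{\bb,\bsg}\big)\,.
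\end{equation}
By Lemma \ref{lemA2}, on bounded sets of rapidities these kernels define uniformly bounded operators, which converge strongly as $\eps\to0^+$. We call the limit $K_{\bt\bsg}$.

\begin{prop}\label{propGram}
The operator of $\mf F$ associated with $\op p$ has the kernel
\begin{equation}\label{Gram}
\mc M(\ba;\bb)=\sum_{\bt,\bsg}K_{\bt\bsg}(\ba;\bb)\;\op p\big(q(\bb\,|\,\bsg)-q(\ba\,|\,\bt)\big)\,.
\end{equation}
In particular, $\sum_{\bt,\bsg}K_{\bt\bsg}$ is the kernel of the identity of $\mf h$.
\end{prop}

\Proof
Both sides are locally bounded operators. It is thus enough to compare them as distributions near a point where the $\alpha_a$ are pairwise distinct and so are the $\beta_b$. There the singular factors depend on independent differences $\alpha_a-\beta_b$, which belong to disjoint pairs.

First expand $\mc F(\rv\ba+\ii\pi-\ii0,\bb)$ by \eqref{FF}, and call $-\tau_a$ the sign attached to $\alpha_a+\ii\pi$. By \eqref{sym}, the factors that involve only $\ba$ give $\overline{\psi_{\bt}(\ba)}$. The function $p_{n+m}$ becomes $\op p(q(\bb|\bsg)-q(\ba|\bt))$. By \eqref{Phi} and \eqref{Frel}, the factor linking $\alpha_a$ to $\beta_b$ is the limit of \eqref{vv}, with one exception. For $\tau_a=\sigma_b=+$ it is $1/F(\alpha_a-\beta_b-\ii0)$ instead of $1/F(\alpha_a-\beta_b+\ii0)$. Since $F'(0)=-\ii\kappa^2$,
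\begin{equation}\label{Plemelj}
\frac1{F(x+\ii0)}=\frac1{F(x-\ii0)}+\frac{2\pi}{\kappa^2}\,\delta(x)\,.
\end{equation}

Insert \eqref{Plemelj} in the right-hand side of \eqref{Gram} and expand. This gives a sum over partial pairings $(A_1,B_1)$, in which the paired variables carry the sign $+$. By \eqref{sym}, each $\psi_{\bsg}$ obeys the exchange relation when signs are permuted along with rapidities. Bringing the paired variables to the front therefore produces exactly the two $S$-factors of \eqref{kernel}.

Now consider the pair in first position, $\alpha_1=\beta_1=\theta$. Its one-particle weights multiply to $\kappa^2$, which cancels the denominator in \eqref{Plemelj}. Its interaction with any other variable $(\beta,\sigma)$ of the ket is
\[
\Phi_{+\sigma}(\theta-\beta)\,\exp\big(v^0_{\theta,+},v^0_{\beta,\sigma}\big)=1\,,
\]
by \eqref{Phi} and \eqref{vv}. Its interaction with a variable of the bra is the complex conjugate of such a factor. It also drops out of $q(\bb|\bsg)-q(\ba|\bt)$. So the pair just contributes $2\pi\delta(\alpha_1-\beta_1)$, and we can remove the pairs one after another. By the preceding paragraph, the sum over the remaining signs is $\mc F(\rv{A_2}+\ii\pi-\ii0,B_2)$. We have recovered \eqref{kernel}.

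If $\op p=1$, then $\mc F_0=1$ and $\mc F_n=0$ for $n\ge1$ by Lemma \ref{lemA1}. Only complete pairings survive in \eqref{kernel}, and on ordered rapidities they give the identity. \fin

From \eqref{sym} and \eqref{vv} we read off
\[
\overline{K_{\bt\bsg}(\ba;\bb)}=K_{\bsg\bt}(\bb;\ba)\,,\qquad\overline{K_{\rv\bt\,\rv\bsg}(\rv\ba;\rv\bb)}=K_{-\bt,-\bsg}(\ba;\bb)\,.
\]
Hence the forms $\op O^*$ and $\op J\op O\op J$ are given by \eqref{Gram} with $\op p(q)$ replaced, for real $q$, by $\overline{\op p(-q)}$ and by $\overline{\op p\big(((-1)^{l+1}q_l)_l\big)}$ respectively. Thus $\mf F$ is stable under both operations, and $\op V_\nu^*=\op V_{\bar\nu}$.

\subsection{The energy bounds}\label{sec42}

For a smooth function $h:\R\to\mathbb C$, let $\op V[h]$ be the form on $\mc D_0$ with kernel
\begin{equation}\label{Vh}
\sum_{\bt,\bsg}\ee^{-\sum_a\tau_ah(\alpha_a)}\,K_{\bt\bsg}(\ba;\bb)\,\ee^{\sum_b\sigma_bh(\beta_b)}\,.
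\end{equation}
Then $\op V_\nu=\op V[\ii\pi\nu]$. If $\op N$ is the particle number, we also have
\begin{equation}\label{period}
\op V[h+\ii\pi]=(-1)^{\op N}\,\op V[h]\,(-1)^{\op N}\,.
\end{equation}

\begin{prop}\label{propWeyl}
Let $h(\theta)=\int\hat h(\xi)\ee^{-\ii\xi\theta}\dd\xi$ be real, smooth and compactly supported. Then $\op V[h]$ is bounded, and $\|\op V[h]\|\le\ee^{\mc E(h)}$, where
\begin{equation}\label{Eh}
\mc E(h)=\frac12\int\frac{|\hat h(\xi)|^2\,\dd\xi}{\varrho(\xi)\cosh^2(\pi\xi/2)}\ \le\ \frac{\|h\|_{L^2}^2}{4\pi^2\mf b\bh}+C\|h'\|_{L^2}^2\,.
\end{equation}
\end{prop}

\Proof
The weight $1/[\varrho(\xi)\cosh^2(\pi\xi/2)]$ is smooth and even. It equals $1/(\pi\mf b\bh)$ at the origin and grows linearly. It is therefore at most $1/(\pi\mf b\bh)+C\xi^2$, which gives the inequality in \eqref{Eh}.

In the bosonic Fock space over $\mf k$, let $e(v)$ be the exponential vectors, so that $(e(v'),e(v))=\ee^{(v',v)}$. For $\Psi\in\mc D_0$ define
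\[
\op T^\eps\Psi=\sum_m\int_{\R^m_>}\frac{\dd^m\beta}{(2\pi)^m}\,\Psi^{(m)}(\bb)\sum_{\bsg}\psi_{\bsg}(\bb)\,e\big(v^\eps_{\bb,\bsg}\big)\,.
\]
The form $(\op T^\eps\Psi',\op T^\eps\Psi)$ has kernel $\sum_{\bt,\bsg}K^\eps_{\bt\bsg}$. By Proposition \ref{propGram},
\begin{equation}\label{isom}
\lim_{\eps\to0^+}\|\op T^\eps\Psi\|=\|\Psi\|\,.
\end{equation}
For $\zeta\in\mf k$, the Weyl operator $\op D(\zeta)$ is unitary and satisfies
\[
\big(e(v'),\op D(\zeta)e(v)\big)=\exp\big\{-\tfrac12\|\zeta\|^2+(v',\zeta)-(\zeta,v)+(v',v)\big\}\,.
\]
Choose $\bar\zeta=-\hat h/[\varrho\cosh(\pi\xi/2)]$, so that $\frac12\|\zeta\|^2=\mc E(h)$. By dominated convergence, uniformly in $\theta$,
\[
-(\zeta,v^\eps_{\theta,\sigma})\ \longrightarrow\ \sigma\int\hat h(\xi)\big(1+\sigma\tanh\tfrac{\pi\xi}2\big)\ee^{-\ii\xi\theta}\dd\xi=\sigma h(\theta)+\ii f(\theta)\,.
\]
The function $f$ does not depend on $\sigma$, and it is real because $h$ is real. By conjugation, $(v^\eps_{\theta,\tau},\zeta)\to-\tau h(\theta)+\ii f(\theta)$. Let $\Gamma$ be the unitary multiplication by $\ee^{\ii\sum_jf(\beta_j)}$ on $\mf h$. Lemma \ref{lemA2} now gives
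\[
\lim_{\eps\to0^+}\big(\op T^\eps\Psi',\op D(\zeta)\op T^\eps\Psi\big)=\ee^{-\mc E(h)}\big(\Psi',\Gamma\,\op V[h]\,\Gamma\Psi\big)\,.
\]
By \eqref{isom}, the left-hand side has modulus at most $\|\Psi'\|\,\|\Psi\|$. \fin

\begin{theorem}\label{thmenergy}
\begin{itemize}
\item[i)] For $L\ge2$ and $0\le\Re\nu\le1$, with $C$ depending only on $\mf b$,
\[
\|\Pi_L\op V_\nu\Pi_L\|\le\exp\Big\{\Big(\frac L{2\mf b\bh}+C\Big)\,\Re\big[\nu(1-\nu)\big]\Big\}\,.
\]
In particular \eqref{introbound} holds.
\item[ii)] For every $\op O\in\mf F$ there are $C,K$ such that $\|\bs 1_{\op H\le E}\,\op O\,\bs 1_{\op H\le E}\|\le C(1+E)^K$ for all $E\ge0$.
\end{itemize}
\end{theorem}

\Proof
i) Let $0\le\chi_L\le1$ be a smooth cutoff, equal to one on $[-L,L]$, supported in $[-L-1,L+1]$, and with $|\chi_L'|\le2$. By \eqref{Eh},
\[
\mc E(\pi\chi_L)\le\Lambda:=\frac L{2\mf b\bh}+C\,.
\]
The form $\Pi_L\op V[h]\Pi_L$ only depends on the restriction of $h$ to $[-L,L]$. Proposition \ref{propWeyl} and \eqref{period} thus give $\|\Pi_L\op V_\nu\Pi_L\|\le\ee^{\Lambda t^2}$ for $\nu=\ii t$ and for $\nu=1+\ii t$, $t\in\R$. On both lines, $t^2=\Re[\nu(1-\nu)]$.

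Let $\Psi,\Psi'\in\Pi_L\mc D_0$ be unit vectors. By \eqref{Vh}, $(\Psi',\op V_\nu\Psi)$ is a Laurent polynomial in $\ee^{\ii\pi\nu}$. So $\ee^{-\Lambda\nu(1-\nu)}(\Psi',\op V_\nu\Psi)$ is holomorphic and bounded in the strip $0\le\Re\nu\le1$, and has modulus at most one on its boundary. The three-lines theorem proves the claim. Finally, $\bs 1_{\op H\le E}\le\Pi_L$ as soon as $L\ge\ln(2E/\ms)$.

\smallskip
ii) We may assume that $E$ is large, put $L=\ln(2E/\ms)$, and by \eqref{period} take $0\le\Re\nu\le1$. For odd $l$, \eqref{Gram} shows that multiplying $\op p$ by $q_l$ amounts to taking a commutator with the multiplication by $\sum_j\ee^{l\beta_j}$. That operator commutes with $\op H$ and is $\mathrm O(E^{|l|+1})$ on $\op H\le E$. So we may assume that only even $l$ occur in $M$. By polarisation, it is enough to treat $M=\big(\sum_ly_lq_l\big)^j$, where the sum is finite, the $l$ are even and the $y_l$ are real.

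Let $l_0=1+\max|l|$ and $u(\theta)=\ee^{-l_0L}\sum_ly_l\ee^{l\theta}$. Then $\sup|\chi_Lu|$ and $\mc E(\chi_Lu)$ are bounded uniformly in $L$. For unit vectors $\Psi,\Psi'$ of energy at most $E$, consider the entire function
\[
\varphi(t)=\big(\Psi',\op V[\ii\pi\nu+tu]\Psi\big)\,,\qquad\text{for which}\qquad\varphi^{(j)}(0)=\ee^{-jl_0L}\,(\Psi',\op O\Psi)\,.
\]
For real $t$ we repeat the argument of i), using $\mc E(h+h')\le2\mc E(h)+2\mc E(h')$. This gives
\[
|\varphi(t)|\le\exp\big\{2\Lambda\Re[\nu(1-\nu)]+2t^2\mc E(\chi_Lu)\big\}\le CE^{K_0}\qquad(-1\le t\le1)
\]
for some $K_0$. On the other hand, the particle numbers are at most $E/\ms$. So Lemma \ref{lemA2} gives the crude bound $|\varphi(t)|\le\exp(CE^3)$ for complex $|t|\le1$.

In each half of the unit disc, the harmonic measure of the arc is at most $C|\Im t|$ for $|t|\le1/2$. The two-constants theorem yields $|\varphi(t)|\le CE^{K_0}\exp(CE^3|\Im t|)$ there. Cauchy's estimate on the circle $|t|=E^{-3}$ then gives $|\varphi^{(j)}(0)|\le C_jE^{K_0+3j}$. Since $\ee^{jl_0L}$ is a power of $2E/\ms$, the claim follows. \fin

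\section{The Wightman fields}\label{sec5}

\subsection{The smeared operators}

The next lemma is the standard consequence of energy bounds, see \cite{FH}.

\begin{lemma}\label{lemsmear}
Every $\op O\in\mf F$ extends to a continuous form on $\mc D$. For $g\in\mc S(\R^{1,1})$, the form $\op O[g]$ is an operator from $\mc D$ to $\mc D$. For each $l$ there are $l'$ and a Schwartz seminorm $|\cdot|$ such that $\|\op O[g]\Psi\|_l\le|g|\,\|\Psi\|_{l'}$.
\end{lemma}

\Proof
Let $\op Q_j$ be the spectral projection of $1+\op H$ on $[2^j,2^{j+1})$. By Theorem \ref{thmenergy}, $\|\op Q_i\op O\op Q_j\|\le C2^{K\max(i,j)}$. This gives the first claim, and the same bound for $\op O[g]$ with an extra factor $\|g\|_{L^1}$.

Let $i\ge j+2$ and $X=\op Q_iX\op Q_j$. Since $1+\op H\ge2^i$ on the range of $\op Q_i$ and $1+\op H\le2^{i-1}$ on that of $\op Q_j$, we have $\|X\|\le2^{1-i}\|[\op H,X]\|$. Now $[\op H,\op O[g]]=\op O[\ii\partial_0g]$. Iterating, we get for every $s$
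\[
\|\op Q_i\op O[g]\op Q_j\|\le C_s\,2^{(K-s)i}\,\|\partial_0^sg\|_{L^1}\qquad(i\ge j+2)\,.
\]
Summing over $i$ and $j$ gives the estimate. \fin

Since $\op O[g]^*\supset\op O^*[\bar g]$, the operator $\op O[g]$ is closable.

\subsection{Local commutativity}

The contour shift in the next proof goes back to the locality argument of \cite{Sm}. Its formulation in terms of $\op Z$ is that of \cite{BC1}.

\begin{lemma}\label{lemwedge}
Let $\op O\in\mf F$, $\supp f\subset-\Wd+x$ and $\supp g\subset\Wd+x$. Then $[\op O[f],\op Z[g]]=0$ on $\mc D$.
\end{lemma}

\Proof
By translation covariance and continuity, it is enough to prove that $[\op O,\op Z[g]]=0$ between vectors of $\mc D_0$, for $g\in C_c^\infty(\Wd)$. With the notation of \eqref{kernel}, set
\[
\mc C^\eps_\theta(\ba;\bb)=\sum\Delta(A_1|B_1)\,S\big(\rv A\,\big|\rv{A_2}\cup\rv{A_1}\big)\,S(B|B_1\cup B_2)\prod_{\beta\in B_1}\!S(\theta-\beta)\;\mc F\big(\rv{A_2}+\ii\pi-\ii\eps,\theta,B_2\big)\,.
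\]
The kernel of $\op Oz^\dagger(\theta)$ is $\mc M(\ba;(\theta,\bb))$. In \eqref{kernel}, the terms in which $\theta$ is paired add up to the kernel of $z^\dagger(\theta)\op O$. The other terms are the limit of $\mc C^\eps_\theta$.

Similarly, the kernel of $z(\theta)\op O$ is $\mc M((\theta,\ba);\bb)$. The terms in which $\theta$ is paired add up to the kernel of $\op Oz(\theta)$. The others carry the factor $\prod_{\alpha\in A_1}S(\alpha-\theta)$, which equals $\prod_{\beta\in B_1}S(\theta+\ii\pi-\beta)$. They are thus the limit of $\mc C^\eps_{\theta+\ii\pi-\ii\eps}$.

The function $g^+$ is entire and $g^+(\theta+\ii\pi)=g^-(\theta)$. For $y\in\Wd$ and $0\le\Im\theta\le\pi$ we have $|\ee^{\ii p(\theta)\cdot y}|\le1$. Integration by parts then shows that $g^+$ decays faster than any power of $\cosh\Re\theta$, uniformly in this strip.

The matrix elements of $\mc C^\eps_\theta$ are holomorphic near $0\le\Im\theta\le\pi-\eps$. When $\Re\theta$ is far from the supports of the wave functions, the dependence on $\theta$ is through bounded one-particle multipliers and a polynomial in $\ee^{\pm\theta}$. By Lemma \ref{lemA2}, the matrix elements are then $\mathrm O(\ee^{C|\Re\theta|})$, uniformly in $\eps$. Cauchy's theorem gives
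\[
\int_\R g^+(\theta)\,\mc C^\eps_\theta\,\dd\theta=\int_\R g^+(\theta+\ii\pi-\ii\eps)\,\mc C^\eps_{\theta+\ii\pi-\ii\eps}\,\dd\theta\,.
\]
We let $\eps\to0^+$, using Lemma \ref{lemA2} for bounded $\theta$ and dominated convergence for the tails. The result is $[\op O,z^\dagger(g^+)]=[z(g^-),\op O]$, which is the claim. \fin

\begin{prop}\label{proploc}
Let $\op O\in\mf F$. The closure of $\op O[f]$ is affiliated with $\mc R(x)'$ if $\supp f\subset-\Wd+x$, and with $\mc R(x)$ if $\supp f\subset\Wd+x$. Moreover, $[\op O_1[f_1],\op O_2[f_2]]=0$ on $\mc D$ whenever $\op O_1,\op O_2\in\mf F$ and $f_1,f_2$ have space-like separated supports.
\end{prop}

\Proof
Let $\supp f\subset-\Wd+x$, and let $g$ be real and supported in $\Wd+x$. On $n$-particle vectors,
\[
\|z^\#(u)\Psi\|_l\le\sqrt{n+1}\,\|(1+\ms\cosh)^lu\|\,\|\Psi\|_l\,.
\]
Hence, for a finite particle vector $\Psi\in\mc D$, the series for $\ee^{\ii\op Z[g]}\Psi$ converges in $\mc D$. If $\Psi'$ is another such vector, Lemmas \ref{lemsmear} and \ref{lemwedge} give, term by term,
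\[
\big(\Psi',\op O[f]\,\ee^{\ii\op Z[g]}\Psi\big)=\big(\ee^{-\ii\op Z[g]}\Psi',\op O[f]\Psi\big)\,.
\]
These vectors form a core for the closure of $\op O[f]$. The closure therefore commutes with the generators of $\mc R(x)$, which is the first claim.

Next, $\op J\op O[f]\op J=(\op J\op O\op J)[f^*]$, where $f^*(y)=\overline{f(-y)}$ and $\op J\op O\op J\in\mf F$. If $\supp f\subset\Wd+x$, the closure of this operator is affiliated with $\mc R(-x)'$. The second claim follows from \eqref{duality}.

For the last claim, cutoffs and partitions of unity reduce us to supports lying in $-\Wd+x$ and $\Wd+x$. Let $X_1,X_2$ be the two closures, and put $X_{j,n}=X_j\bs 1_{[0,n]}(|X_j|)$. These bounded operators belong to $\mc R(x)'$ and $\mc R(x)$ respectively, so they commute. On $\mc D$ we have $X_{j,n}\to X_j$ and $X_{j,n}^*\to X_j^*$ strongly. Hence $(X_1^*\Psi',X_2\Psi)=(X_2^*\Psi',X_1\Psi)$ for all $\Psi,\Psi'\in\mc D$. \fin

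\subsection{The scattering states}

Let $\op O\in\mf F$ be spinless, with $\mc F_1=1$. Examples are suitable multiples of the Sinh-Gordon field and of $\op V_\nu$ for $\nu\notin\Z$, since $\op V_\nu$ has $\mc F_1=2\kappa\sin\pi\nu$.

Let $u_1,\dots,u_n\in C_c^\infty(\R)$ have ordered supports, $\supp u_1>\dots>\supp u_n$. Choose $g_j$ with $g_j^+=u_j$ and with $\tilde g_j$ supported in a small neighbourhood of $p(\supp u_j)$. The Haag--Ruelle test functions $g_{j,t}$ are defined by
\[
\tilde g_{j,t}(p)=\tilde g_j(p)\exp\big\{\ii t\big(p_0-\sqrt{\ms^2+p_1^2}\,\big)\big\}\,.
\]

\begin{prop}\label{propscat}
The following limits hold in $\mc D$, with errors $\mathrm O(|t|^{-\infty})$:
\begin{align*}
\lim_{t\to+\infty}\op O[g_{1,t}]\cdots\op O[g_{n,t}]\,\Omega&=z^\dagger(u_n)\cdots z^\dagger(u_1)\,\Omega\,,\\
\lim_{t\to-\infty}\op O[g_{n,t}]\cdots\op O[g_{1,t}]\,\Omega&=z^\dagger(u_1)\cdots z^\dagger(u_n)\,\Omega\,.
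\end{align*}
\end{prop}

\Proof
We adapt the argument of \cite{Le03,Le08}. By the support of $\tilde g_j$, we have $\op O[g_{j,t}]\Omega=z^\dagger(u_j)\Omega$ and $\op Z[g_{j,t}]=z^\dagger(u_j)$ for all $t$. The Schwartz seminorms of $g_{j,t}$ grow polynomially in $t$. By non-stationary phase \cite{He}, $g_{j,t}$ is supported in $t\,\mc V_j$ up to a term that is $\mathrm O(|t|^{-\infty})$ in $\mc S$. Here $\mc V_j$ is a small neighbourhood of $\{(1,\tanh\theta):\theta\in\supp u_j\}$.

For $t>0$ there is a point $x_t$ such that $t\mc V_1\subset-\Wd+x_t$ and $t\mc V_j\subset\Wd+x_t$ for $j\ge2$. By induction on $n$ and Lemmas \ref{lemsmear} and \ref{lemwedge}, up to errors $\mathrm O(t^{-\infty})$ in $\mc D$,
\[
\op O[g_{1,t}]\cdots\op O[g_{n,t}]\,\Omega\simeq\op O[g_{1,t}]\,\op Z[g_{n,t}]\cdots\op Z[g_{2,t}]\,\Omega\simeq\op Z[g_{n,t}]\cdots\op Z[g_{2,t}]\,\op O[g_{1,t}]\,\Omega\,.
\]
The last vector is the stated limit. For $t<0$ the spatial order is reversed, and the same argument applies. \fin

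\subsection{The main theorem}

\begin{theorem}\label{thmmain}
Let $0<\mf b<1/2$.
\begin{itemize}
\item[i)] The fields of $\mf F$ satisfy the Wightman axioms on $\mf h$, with invariant domain $\mc D$ and Schwartz test functions. The vacuum is already cyclic for the Sinh-Gordon field alone, and for each $\op V_\nu$ with $\nu\notin\Z$.
\item[ii)] For all $k$ and all $\op O_1,\dots,\op O_k\in\mf F$, the series $\sum_{\bs r}\mc W_{\bs r}[g]$ converges absolutely for every $g\in\mc S\big((\R^{1,1})^k\big)$. Its sum is the Wightman distribution of these fields, so that \eqref{intro} holds. On $\mc X_+$ it is the real-analytic function $\sum_{\bs n}w_{\bs n}$.
\item[iii)] The theory is asymptotically complete. For $\bb\in\R^n_>$, the incoming state is $|\bb\rangle$ and the outgoing state is $|\rv\bb\rangle$. The $n$-particle $S$-matrix is therefore $\prod_{a<b}S(\beta_{ab})$.
\item[iv)] For every non-empty double cone $\mc O=(\Wd+y)\cap(-\Wd+x)$, the vacuum is cyclic for the local algebra $\mc R(y)\cap\mc R(x)'$.
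\end{itemize}
\end{theorem}

\Proof
The spectrum condition and the uniqueness of the vacuum are built into $\mf h$. Temperedness and invariance of $\mc D$ are given by Lemma \ref{lemsmear}, and $\mf F$ is stable under adjoints. Translation covariance holds by definition. By \eqref{Gram}, the field associated with a monomial $M=q_{l_1}\cdots q_{l_j}$ transforms under boosts with spin $l_1+\dots+l_j$. Local commutativity is Proposition \ref{proploc}. The limits in Proposition \ref{propscat} are total in $\mf h$ for either sign of $t$. This proves cyclicity, hence i). Together with \eqref{exch}, it also proves iii).

For ii), suppose first that the $\tilde g_j$ have compact support. Then all intermediate energies are bounded, and so are all rapidities. By Lemma \ref{lemA2}, the regularised kernels of \cite{KS1} are uniformly bounded and converge strongly. Hence $\mc W_{\bs r}[g_1\otimes\dots\otimes g_k]$ equals the operator product with index $\bs r$ in \eqref{intro}. Both are continuous in the $g_j$, so they agree for all Schwartz functions.

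We have $\|\op P_r\Psi\|_l\le(1+\ms r)^{-s}\|\Psi\|_{l+s}$. By Lemma \ref{lemsmear} and the kernel theorem, for each $s$ there is a Schwartz seminorm such that $|\mc W_{\bs r}[g]|\le(1+|\bs r|)^{-s}|g|$. Since $\sum_r\op P_r$ converges to the identity in $\mc D$, the sum is the vacuum expectation value. The last statement of ii) is Theorem \ref{thmconv}.

For iv), let $\mc A=\mc R(y)\cap\mc R(x)'$. By Proposition \ref{proploc}, the closures of the $\op O[f]$ with $\supp f\subset\mc O$ are affiliated with $\mc A$. The projection on $\overline{\mc A\Omega}$ lies in $\mc A'$, so it commutes with these closures. Its range thus contains all polynomials in such $\op O[f]$ applied to $\Omega$. These vectors are dense, by i) and the Reeh--Schlieder theorem \cite{SW}. \fin

\section{Conclusion}

The multipoint series of the Sinh-Gordon bootstrap converge for every admissible operator, at totally space-like separations and in the forward tube. For the exponential fields and their descendants, they are the correlation functions of an asymptotically complete Wightman theory with the prescribed scattering. Proposition \ref{propcounter} shows that some restriction on the operators is necessary for the latter statement. We have not determined whether $\mf F$ contains every tempered solution of the bootstrap axioms, nor whether the exponent $5$ in Theorem \ref{thmconv} can be lowered. We have also not identified this theory with the one defined by the Euclidean path integral.

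\appendix

\section{Auxiliary results}

\subsection{The minimal form factor}\label{appF}

We use the following standard facts \cite{FMS,Koz}. For $0<\Im\beta<2\pi$,
\begin{equation}\label{Fint}
-\ln F(\beta)=\int_\R\varrho(\xi)\,\ee^{\pi\xi+\ii\xi\beta}\,\dd\xi\,,\qquad\varrho(\xi)=\frac{\mu(\xi)}{2\xi\sinh\pi\xi}\,,\qquad\mu(\xi)=\frac{2\sinh(\pi\mf b\xi)\sinh(\pi\bh\xi)}{\cosh(\pi\xi/2)}\,.
\end{equation}
The weight $\varrho$ is even and positive, and $\varrho(0)=\pi\mf b\bh$. The function $F$ is meromorphic on $\mathbb C$. In a strip slightly wider than $0\le\Im\beta\le2\pi$ it is holomorphic, tends to one at infinity, and vanishes only at $0$ and $2\ii\pi$. It satisfies $\overline{F(\beta)}=F(-\bar\beta)$ and
\begin{equation}\label{Frel}
F(\beta)=S(\beta)F(-\beta)\,,\qquad F(\beta+2\ii\pi)=F(-\beta)\,,\qquad F(\beta)F(\beta+\ii\pi)=\frac{\sinh\beta}{\sinh\beta+\ii\mf s}\,.
\end{equation}
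In particular $F'(0)=-\ii\kappa^2$.

\subsection{Auxiliary identities}

The next lemma is known \cite{BK,FL}. We include the proof to fix the signs.

\begin{lemma}\label{lemA1}
Let the $p_n$ be entire, $2\ii\pi$-periodic, symmetric, of definite spin, and satisfy \eqref{growth} and \eqref{rec}. Then \eqref{FF} solves the bootstrap axioms I--IV. If all $p_n$ equal one, then $\mc F_n=0$ for $n\ge1$.
\end{lemma}

\Proof
The exchange, cyclicity and boost axioms follow from \eqref{sym} and \eqref{Frel}. Put $\beta_1=\alpha+\ii\pi$ and $\beta_2=\beta$. Only the terms with $\sigma_1=-\sigma_2$ have a pole at $\alpha=\beta$.

For $(\sigma_1,\sigma_2)=(-,+)$, the pair contributes $\kappa^2/F(\alpha-\beta)\sim\ii/(\alpha-\beta)$, and by \eqref{Phi} its interactions with the other variables cancel. For $(+,-)$, it contributes $\kappa^2/F(\beta-\alpha)\sim-\ii/(\alpha-\beta)$, and by \eqref{Frel} these interactions multiply to $\prod_aS(\beta-\beta_a)$. With \eqref{rec} we obtain the residue axiom
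\[
-\ii\operatorname*{Res}_{\alpha=\beta}\mc F_{n+2}(\alpha+\ii\pi,\beta,\bb)=\Big\{1-\prod_aS(\beta-\beta_a)\Big\}\,\mc F_n(\bb)\,.
\]

Now let $p_n=1$. The function $\mc F_n/\prod_{a<b}F(\beta_{ab})$ is symmetric and is rational in $\ee^{\beta_1}$. Its possible poles are simple and lie at $\beta_1=\beta_a$ and $\beta_1=\beta_a+\ii\pi$. The former are excluded by symmetry. The residues at the latter vanish for $n=2$ because the product above is empty, and for $n>2$ by induction. The function tends to zero as $\Re\beta_1\to\pm\infty$, because $\sum_{\sigma_1}\sigma_1=0$. So it vanishes identically. \fin

\subsection{Local bounds on the singular kernels}

\begin{lemma}\label{lemA2}
Let $L\ge2$. For small $\eps>0$, the kernel $K^\eps_{\bt\bsg}$ defines an operator from $L^2([-L,L]^m)$ to $L^2([-L,L]^n)$ of norm at most $\exp\{C(n+m)^2L\}$, where $C$ depends only on $\mf b$. These operators converge strongly as $\eps\to0^+$. For $\op O\in\mf F$, each term of the expansion \eqref{FF} of $\mc F(\rv\ba+\ii\pi-\ii\eps,\bb)$ also defines operators that are bounded uniformly in $\eps$ and converge strongly. The same then holds for the regularised version of \eqref{kernel}.
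\end{lemma}

\Proof
Put $N=n+m$. For each of the two signs, the variables carrying that sign contribute to $K^\eps_{\bt\bsg}$ a factor
\[
\frac{\prod_{a<b}\alpha_{ab}\,\prod_{a<b}\beta_{ab}}{\prod_{a,b}(\alpha_a-\beta_b\pm2\ii\eps)}\,.
\]
All the remaining factors are regular. Up to a sign, the displayed expression is a Cauchy determinant completed by Vandermonde rows, see also \cite[Lemma A.2]{KS1}. By Laplace expansion, it is a signed sum over pairings of $\prod_{\rm pairs}(\alpha_a-\beta_b\pm2\ii\eps)^{-1}$ times the Vandermonde product of the unpaired variables.

Hence $K^\eps_{\bt\bsg}$ is a sum of at most $N!$ terms of the form $R_\eps\prod_{\rm pairs}(\alpha_a-\beta_b\pm2\ii\eps)^{-1}$, with disjoint pairs. Here $R_\eps$ is a constant of modulus $\kappa^N$ times a product of $\mathrm O(N^2)$ functions, each of a single difference of variables. These functions and their first four derivatives are $\mathrm O(L)$ on $[-2L-2,2L+2]$, and they converge uniformly as $\eps\to0^+$.

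Multiply $R_\eps$ by a smooth cutoff in each variable and write the result as a Fourier integral. Integrating by parts twice in each variable shows that its Fourier transform is bounded by $\ee^{CN^2L}\prod_j(1+\xi_j^2)^{-1}$. This transform also converges pointwise. Each plane wave acts by unitary multiplications on the two sides.

What remains is a tensor product of two kinds of operators. The convolutions with $(x\pm2\ii\eps)^{-1}$ have norm at most $2\pi$ and converge strongly. The rank-one maps attached to the unpaired variables have norm at most $\sqrt{2L}$. Dominated convergence proves the claims on $K^\eps_{\bt\bsg}$.

The terms of $\mc F(\rv\ba+\ii\pi-\ii\eps,\bb)$ have the same structure, with $-\ii\eps$ in the denominators. Finally, the Dirac masses and $S$-factors in \eqref{kernel} only tensor these operators with the identity and compose them with unitaries. \fin

\end{document}
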